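\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheoremA}{Main Theorem A}
\newtheorem*{maintheoremB}{Main Theorem B}
\newtheorem*{maintheoremC}{Main Theorem C}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\bK}{\mathbf K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
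\newcommand{\Mean}{\operatorname{Mean}}
\newcommand{\supp}{\operatorname{supp}}

\title[Restriction exponents of self-similar measures]
{Exact Fourier Restriction Exponents for Self-Similar Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every real $s\ge2$ we determine the growth exponent of the local
$L^2(\mu)\to L^s$ Fourier extension constant of a self-similar measure
$\mu$ on the line. The only hypothesis is an exponential separation
condition, which holds for all algebraic and for almost all real parameters.
Unequal ratios, arbitrary weights and exact overlaps are allowed. This gives
the exact global restriction range, apart from its endpoint, for almost
every self-similar measure on the line.

When all ratios equal $\lambda$, and $\lambda$ avoids a set of Hausdorff
dimension zero, the range is decided by comparing $\lambda$ with a single
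moment of the digit law. For the Bernoulli convolution with such a ratio
$\lambda<1/2$, the critical extension exponent is the solution $s$ of
$\int_0^1|\cos\pi x|^s\dd x=\lambda$.

The proof applies Shmerkin's inverse theorem in frequency space. A trace
inequality makes this possible by showing that near-extremizers can be
replaced by tensor products.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Put $e(x)=e^{-2\pi ix}$, and let $\widehat\nu(\xi)=\int e(\xi x)\dd\nu(x)$
be the Fourier transform of a finite complex measure $\nu$. Given a
probability measure $\mu$ on $\R$ and $s\ge2$, we study the extension
estimate
\begin{equation}\label{eq:ext}
 \|\widehat{g\mu}\|_{L^s(\R)}\lesssim\|g\|_{L^2(\mu)}
 \qquad(g\in L^2(\mu)).
\end{equation}
It is dual to restriction from $L^p(\R)$ to $L^2(\mu)$ with $p=s/(s-1)$.
The supremum of the admissible $p\in[1,2]$ is denoted by
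$p_{\rm res}(\mu)$.

Mockenhaupt, Mitsis and Bak--Seeger \cite{Mo,Mi,BS} derive \eqref{eq:ext}
from a mass bound and power Fourier decay. Carnovale, Fraser and de Orellana
\cite{CFO1,CFO2} refine this by using the Fourier spectrum and the
$L^q$-dimensions. The classical range cannot be enlarged in general
\cite{HL}, but for a given measure it may be far from the truth. Optimal
ranges have been obtained for random or specially designed measures, through
convolution powers \cite{Ch,CS,SS} or $\Lambda(p)$ alphabets \cite{LW}.

Li \cite{Li} recently showed that dimension data do not determine the range,
and asked which multiscale quantity does. For Moran measures with integer
scales and bounded one-level frame bounds, he proved that \eqref{eq:ext}
with $s>2$ is equivalent to summability of the $s$th moments of the digit
masks at their nonzero grid frequencies. Every measure for which this
criterion gives a nontrivial estimate has dimension one. It leaves open the
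most classical case.
\begin{quote}
\emph{What is the restriction range of a self-similar measure, and in
particular of a Bernoulli convolution?}
\end{quote}

Let $I$ be a finite set with at least two elements, let
$\varphi_i(x)=r_ix+t_i$ with $0<|r_i|<1$, and let $(p_i)_{i\in I}$ be a
positive probability vector. Throughout, $\mu$ is the probability measure
satisfying
\[
 \mu=\sum_{i\in I}p_i\,\varphi_i\mu,
\]
where $\varphi_i\mu$ is the push-forward. For a word $w=i_1\cdots i_n$ we
write $\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}(x)=\varphi_w(x)=r_wx+t_w$
and $p_w=p_{i_1}\cdots p_{i_n}$. Its prefix of length $j$ is $w|j$. Let
$\cR$ be the set of all ratios $r_w$, including the ratio $1$ of the empty
word. For $r\in\cR$ put
\[
 W_r=\{w:r_w=r\},\qquad \cH_r=\ell^2(W_r),\qquad
 F_h(\xi)=\sum_{w\in W_r}\sqrt{p_w}\,h_w\,e(\xi t_w)\quad(h\in\cH_r).
\]
With $\Mean G=\lim_{T\to\infty}T^{-1}\int_0^TG$, define
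\begin{equation}\label{eq:moments}
 \Lambda_s(r)=\max_{\|h\|=1}\Mean|F_h|^s,\qquad
 P(s)=\sup_{r\in\cR\setminus\{1\}}
 \frac{\log(\Lambda_s(r)/|r|)}{\log(1/|r|)}.
\end{equation}
The mean is an integral over a torus. Thus $\Lambda_s(r)$ depends only on
the weights and on the exact integer linear relations among the points
$t_w$, $w\in W_r$. Since $|F_h|\le\|h\|$, the function $P$ is nonincreasing
and at most one. We set
\[
 s_c(\mu)=\inf\{s\ge2:P(s)\le0\}\in[2,\infty].
\]

We need one Diophantine hypothesis. Let $\Gamma$ be the additive group
generated by the numbers $r_wt_i$. For a finite set $D\subset\Gamma$ put
\[
 \Delta_n(D)=\Bigl\{\sum_{j=0}^nr_{w|j}\,d_j:\ w\in I^n,\ d_0,\dots,d_n\in D\Bigr\}.
\]
\begin{enumerate}
\item[(S)] For every finite $D\subset\Gamma$ there is $c>0$ such that, for
infinitely many $n$, all nonzero elements of $\Delta_n(D)$ have modulus at
least $c^n$.
\end{enumerate}
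This is a version of Hochman's exponential separation \cite{Ho} for enlarged
digit sets, with exact coincidences permitted. It holds whenever all $r_i$
and $t_i$ are algebraic. For any fixed $(t_i)$, it also holds for almost
every $(r_i)$; see Proposition~\ref{prop:S}.

Our first result computes the growth of the local extension constant
\[
 E_s(R)=\sup\Bigl\{\int_0^R|\widehat{g\mu}(\xi)|^s\dd\xi:
 \|g\|_{L^2(\mu)}\le1\Bigr\}.
\]

\begin{maintheoremA}[Theorem~\ref{thm:main} and Corollary~\ref{cor:global}]
Assume \textup{(S)}. For every real $s\ge2$,
\[
 \lim_{R\to\infty}\frac{\log E_s(R)}{\log R}=\max\{0,P(s)\}.
\]
In particular, $E_s(R)\lesssim_\eps R^\eps$ for all $\eps>0$ and $R\ge1$ if
and only if $\Lambda_s(r)\le|r|$ for all $r\in\cR$.

If $\widehat\mu$ also has power decay, then \eqref{eq:ext} holds for
$s>s_c(\mu)$ and fails for $2\le s<s_c(\mu)$. Hence $p_{\rm res}(\mu)$ is
the exponent conjugate to $s_c(\mu)$. For fixed distinct $t_i$, both
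hypotheses hold for almost every $(r_i)\in(0,1)^I$ and all weights.
\end{maintheoremA}

For equal ratios the criterion typically collapses to a single level. Given
a digit law $\nu=\sum_ip_i\delta_{t_i}$, put
\[
 \Lambda_s(\nu)=\max_{\|h\|=1}
 \Mean\Bigl|\sum_{i\in I}\sqrt{p_i}\,h_i\,e(\xi t_i)\Bigr|^s.
\]

\begin{maintheoremB}[Theorem~\ref{thm:homogeneous}]
Suppose $\nu$ is not a point mass. Let $\mu_\lambda$ be the law of
$\sum_{n\ge0}\lambda^nX_n$, where the $X_n$ are independent with law $\nu$.
For all $\lambda\in(0,1)$ outside a set of Hausdorff dimension zero, and all
$s>2$, the estimate \eqref{eq:ext} for $\mu_\lambda$
\[
 \text{holds if }\Lambda_s(\nu)<\lambda
 \qquad\text{and fails if }\Lambda_s(\nu)>\lambda.
\]
\end{maintheoremB}

The Bernoulli convolution $\nu_\lambda$ is the case
$\nu=(\delta_0+\delta_1)/2$. For $\lambda<1/2$ it is the natural measure on
a central Cantor set.

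\begin{maintheoremC}[Corollary~\ref{cor:bernoulli}]
For $0<\lambda<1/2$, let $s(\lambda)>2$ be the unique solution $s$ of
\[
 \int_0^1|\cos\pi x|^s\dd x=\lambda.
\]
For all such $\lambda$ outside a set of Hausdorff dimension zero,
\eqref{eq:ext} holds for $\nu_\lambda$ when $s>s(\lambda)$. When
$2\le s<s(\lambda)$ it fails, even with $\|g\|_{L^\infty(\nu_\lambda)}$ on
the right.
\end{maintheoremC}

For example, $s(4/(3\pi))=3$, $s(3/8)=4$, and
$s(\lambda)\sim2/(\pi\lambda^2)$ as $\lambda\to0$. The necessary condition
coming from dimension is only $s\ge2\log(1/\lambda)/\log2$.

Some nontrivial range was already known for typical parameters, because
power decay holds by the work of Erd\H os, Kahane and Solomyak
\cite{Er,Ka,So}. The decay exponents produced by those arguments are very
small. When $s$ is an even integer, the left side of \eqref{eq:ext} is
computed from the $L^2$ norm of a convolution power, and the methods
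developed for $L^q$ norms of self-similar measures \cite{PS,Sh} are
available. At $s=2$, Main Theorem A is a statement about the Frostman
exponent, of the kind proved by Shmerkin \cite{Sh}. The main content of our
results is for all other $s$, including the interval $2<s<4$. To our
knowledge, no finite critical exponent other than an even integer had been
determined for a singular self-similar measure. The first moment
$\int_0^1|\cos\pi x|\dd x=2/\pi$ appears in a related way in \cite{BKTZ},
which proves $\widehat\mu\in L^1$ when the ratio is chosen independently at
random on every level.

We do not decide the endpoint $s=s_c(\mu)$, or whether $g\equiv1$ witnesses
the failure in Main Theorem C. For algebraic parameters without known power
decay we obtain only the local statement. It is nevertheless effective:
Example~\ref{ex:rational} places the local threshold of $\nu_{2/5}$ between
$3.29$ and $3.56$.

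The one-level iterations of \cite{LW,Li} show that $E_s$ is essentially
submultiplicative. At nonintegral scales they lose a constant on every
level, so they cannot identify its growth rate. We follow instead the
strategy of Hochman and Shmerkin \cite{Ho,Sh}, but in frequency space.
Suppose that $E_s$ grows like a positive power. A near-extremizer must then
spread its $L^s$ mass over frequencies that branch on almost every scale. If
it is a product of a function of the early digits and a function of the late
digits, its $L^s$ mass is a convolution, and Young's inequality is nearly
attained. Shmerkin's inverse theorem then forces the early factor to be
large on a substantial part of a very long interval, where (S) computes its
average.

Near-extremizers need not be products, however, and for general $s$ we
cannot reduce to nonnegative $g$. We therefore replace vectors by positive
operators, normalized in a Schatten class close to the trace class. For this
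perturbed problem, a trace inequality shows that near-equality in
submultiplicativity produces a near-extremal product vector.

We write $U\lesssim V$ if $U\le CV$. Constants may depend on the maps, the
weights, $s$, and any parameter shown as a subscript. On an exponent, a
prime denotes the conjugate exponent.

Section~\ref{sec:growth} treats submultiplicativity and proves the lower
bound. Section~\ref{sec:trace} contains the trace inequality, and
Section~\ref{sec:perturbed} introduces the perturbed problem.
Section~\ref{sec:main} proves the formula for the exponent. Global
estimates, condition (S) and the explicit cases are in
Section~\ref{sec:applications}.

\section{The growth exponent and branching}\label{sec:growth}

Until the end of Section~\ref{sec:main} we fix $s\ge2$ and write $E=E_s$ and
$P=P(s)$. Condition (S) is not used in the present section.

\subsection{Cut sets and local constancy}

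Put $r_-=\min|r_i|$ and $r_+=\max|r_i|$. No word of $W_r$ is a proper prefix
of another, so $\sum_{w\in W_r}p_w\varphi_w\mu\le\mu$. A word with
$|r_w|\ge1/R$ has length at most $\log R/\log(1/r_+)$. Hence, for a constant
$C_0$,
\begin{equation}\label{eq:count}
 \#W_r\le|r|^{-C_0},\qquad
 \#\{r\in\cR:|r|\ge1/R\}\lesssim(\log2R)^{\#I}\quad(R\ge1).
\end{equation}
For $R>1$, let $\cC(R)$ be the set of words with $|r_w|\le1/R$ that have no
proper prefix with this property. Then $r_-/R<|r_w|\le1/R$ on $\cC(R)$, and
$\mu=\sum_{w\in\cC(R)}p_w\varphi_w\mu$.

Fix $A_0$ such that $[-A_0,A_0]$ contains $\supp\mu$ and every $t_w$. Let
$G$ be the Fourier transform of a measure on $[-A_0,A_0]$ with values in a
finite-dimensional space, and let $\|\cdot\|$ be any seminorm on that space.
We have $G=G*\chi$ for a fixed Schwartz function $\chi$. Jensen's inequality
therefore gives
\begin{equation}\label{eq:reproduce}
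 \|G(x)\|^s\lesssim\int_\R\|G(\zeta)\|^s\,\omega(x-\zeta)\dd\zeta,
 \qquad\omega(x)=(1+|x|)^{-2}.
\end{equation}

For a finite set $B\subset\R$ define
\[
 N(B)=\sup_{\|g\|_{L^2(\mu)}\le1}\sum_{\xi\in B}|\widehat{g\mu}(\xi)|^s,
 \qquad N^*(B)=\sup_{r_-\le|c|\le1}N(cB).
\]
By modulating $g$, we see that $N$ is translation invariant and that any
interval of length $R$ may be used in the definition of $E(R)$. For an
integer $L\ge1$,
\begin{equation}\label{eq:sampling}
 E(L)\le N^*(\{0,\dots,L-1\})\lesssim E(L).
\end{equation}
The first bound follows by averaging over translates. The second follows
from \eqref{eq:reproduce}, since
$\sum_{u=0}^{L-1}\omega(cu-\zeta)\lesssim\omega(\zeta/L)$ for
$r_-\le|c|\le1$.

\begin{lemma}\label{lem:discrete}
\begin{enumerate}
\item[\textup{(i)}] Let $h\in\cH_r$ be a unit vector. If the finite set $B$
and the interval $J$ have diameter at most $1/|r|$, then
\[
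 \sum_{\xi\in B}|F_h(\xi)|^s\lesssim N(B),\qquad
 \int_J|F_h|^s\lesssim E(1/|r|).
\]
\item[\textup{(ii)}] For $R>1$,
\[
 E(R)\lesssim(\log2R)^C\max_{r\in\cR,\ |r|\ge r_-/R}\
 \max_{h\in\cH_r,\ \|h\|=1}\int_0^{1/|r|}|F_h|^s.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\sum_{w\in W_r}\sqrt{p_w}h_w\varphi_w\mu=g\mu$ for some
$g$ with $\|g\|_{L^2(\mu)}\le1$. Its Fourier transform is
$F_h(\xi)\widehat\mu(r\xi)$. Choose $0<c_0\le1$ with $|\widehat\mu|\ge1/2$
on $[-c_0,c_0]$. This proves (i) for subsets of $[0,c_0/|r|]$. In general,
split $B$ or $J$ into boundedly many parts and translate each into that
interval. A translation changes only the phases of the $h_w$.

For (ii), put $h_{r,x}(w)=\sqrt{p_w}\,g(\varphi_wx)\one_{\cC(R)}(w)$ for
$w\in W_r$. Then
\[
 \widehat{g\mu}(\xi)=\sum_r\int e(r\xi x)F_{h_{r,x}}(\xi)\dd\mu(x),
 \qquad\sum_r\int\|h_{r,x}\|^2\dd\mu(x)=\|g\|_{L^2(\mu)}^2,
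\]
where $r_-/R<|r|\le1/R$. Apply Minkowski's inequality and \eqref{eq:count}.
\end{proof}

\subsection{Iteration over scales}

The next lemma is the Minkowski iteration of \cite{LW,Li}. We record also
that a level on which the frequency set does not branch costs only a
constant.

\begin{lemma}\label{lem:two-scale}
There is $C_1$ with the following property. Let $L>1/r_-$ be an integer, let
$B\subset\Z$ be finite, and put $B'=\{\lfloor n/L\rfloor:n\in B\}$. Then
\[
 N^*(B)\le C_1(\log2L)^{C_1}E(L)\,N^*(B').
\]
If $n\mapsto\lfloor n/L\rfloor$ is injective on $B$, then
$N^*(B)\le C_1N^*(B')$.
\end{lemma}

\begin{proof}
Fix $r_-\le|c|\le1$ and $\|g\|_{L^2(\mu)}\le1$. For $w\in\cC=\cC(|c|L)$ put
$g_w=g\circ\varphi_w$ and $c_w=cLr_w$. Then $r_-\le|c_w|\le1$,
$\sum_wp_w\|g_w\|_{L^2(\mu)}^2\le1$, and
\[
 \widehat{g\mu}(cn)=\sum_{w\in\cC}p_w\,e(cnt_w)\,\widehat{g_w\mu}(c_wn/L).
\]
Let $B_b=\{n\in B:\lfloor n/L\rfloor=b\}$. For $n\in B_b$, apply
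\eqref{eq:reproduce} to the function
$x\mapsto(\widehat{g_w\mu}(c_wx))_{w\in\cC}$ at $x=n/L\in[b,b+1)$. This
gives
\[
 |\widehat{g\mu}(cn)|^s\lesssim\int_\R
 \Bigl|\sum_{w\in\cC}\sqrt{p_w}\,h^{b,\zeta}_w\,e(cnt_w)\Bigr|^s
 \omega(\zeta)\dd\zeta,\qquad
 h^{b,\zeta}_w=\sqrt{p_w}\,\widehat{g_w\mu}(c_w(b+\zeta)).
\]
For every $h\in\ell^2(\cC)$ we have
\[
 \sum_{n\in B_b}\Bigl|\sum_{w\in\cC}\sqrt{p_w}\,h_w\,e(cnt_w)\Bigr|^s
 \le\Theta\|h\|^s,\qquad\Theta=C(\log2L)^CE(L).
\]
To see this, split $\cC$ according to the value of $r_w$ and use
\eqref{eq:count}, Lemma~\ref{lem:discrete}(i) and \eqref{eq:sampling}. If
every $B_b$ is a single point, Cauchy--Schwarz allows $\Theta=1$. Finally,
Minkowski's inequality in $\ell^{s/2}$ gives, for each $\zeta$,
\[
 \sum_{b\in B'}\|h^{b,\zeta}\|^s
 \le\Bigl(\sum_wp_w\Bigl(\sum_{b\in B'}
 |\widehat{g_w\mu}(c_w(b+\zeta))|^s\Bigr)^{2/s}\Bigr)^{s/2}\le N^*(B').
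\]
Thus $N(cB)\lesssim\Theta N^*(B')$.
\end{proof}

Let $B\subset\{0,\dots,L^\ell-1\}$ and $0\le j<\ell$. We say that $B$
\emph{does not branch at level $j$} if $\lfloor n/L^{j+1}\rfloor$ determines
$\lfloor n/L^j\rfloor$ for $n\in B$.

\begin{proposition}\label{prop:kappa}
The limit $\kappa=\lim_{R\to\infty}\log E(R)/\log R$ exists, and
$\max\{0,P\}\le\kappa\le1$. For every $\delta>0$ there is $L_0(\delta)$ such
that, if $L\ge L_0(\delta)$ and $B\subset\{0,\dots,L^\ell-1\}$ does not
branch at $\beta\ell$ of the levels, then
\begin{equation}\label{eq:branching}
 N(B)\le L^{\ell(\kappa(1-\beta)+\delta)}.
\end{equation}
\end{proposition}

\begin{proof}
We have $1\lesssim E(R)\le R$ for $R\ge1$. Since $N^*(\{0\})=1$, applying
Lemma~\ref{lem:two-scale} $\ell$ times gives
\[
 N^*(B)\le C_1^\ell\bigl((\log2L)^{C_1}E(L)\bigr)^{(1-\beta)\ell}.
\]
Take $B=\{0,\dots,L^\ell-1\}$ and use \eqref{eq:sampling} and the
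monotonicity of $E$. The upper limit of $\log E(R)/\log R$ is then at most
$\log(C_1(\log2L)^{C_1}E(L))/\log L$ for every large $L$, so the limit
exists. The same display now yields \eqref{eq:branching}.

It remains to prove $\kappa\ge P$. Let $h\in\cH_\rho$ and
$h'\in\cH_{\rho'}$ be unit vectors. Concatenation maps
$W_\rho\times W_{\rho'}$ injectively into $W_{\rho\rho'}$. Hence, for each
$\zeta$, the function $\xi\mapsto F_h(\xi)F_{h'}(\rho\xi+\zeta)$ equals
$F_{h''}$ for a unit vector $h''\in\cH_{\rho\rho'}$. Averaging its $s$th
moment over $\zeta$ shows that
$\Lambda_s(\rho\rho')\ge\Lambda_s(\rho)\Lambda_s(\rho')$. The means may be
interchanged because averages of an almost periodic function converge
uniformly over translates. By Lemma~\ref{lem:discrete}(i),
\[
 (\Lambda_s(r)/|r|)^n\le|r|^{-n}\Lambda_s(r^n)\lesssim E(|r|^{-n}).
\]
Let $n\to\infty$ and take the supremum over $r$.
\end{proof}

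\section{A trace inequality}\label{sec:trace}

All Hilbert spaces in this section are finite-dimensional. For a positive
operator $T$ we write $\|T\|_k=(\tr T^k)^{1/k}$, and $vv^*$ is the operator
$h\mapsto\langle h,v\rangle v$. If $T$ acts on a tensor product, put
\[
 \|T\|_\otimes=\max_{\|f\|=\|g\|=1}\langle T(f\otimes g),f\otimes g\rangle.
\]
We use the Araki--Lieb--Thirring inequality \cite{Ar}: for positive
operators $B,G$, and for $t\ge1$ and $\alpha>0$,
\begin{equation}\label{eq:ALT}
 \tr(B^{1/2}GB^{1/2})^{t\alpha}\le\tr(B^{t/2}G^tB^{t/2})^\alpha.
\end{equation}

The first bound below is essentially King's inequality for entanglement
breaking channels \cite{Ki}. The second describes near-equality in it: if
$\|T\|_k$ is close to $\|S\|_k$, then so is the value of $T$ on some product
vector, up to a small power of the dimension.

\begin{lemma}\label{lem:trace}
Let $k\ge2$ be an even integer. Let $v_j$ be finitely many vectors in a
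space of dimension $d_1$, and let $T_j$ be positive operators on a space of
dimension $d_2$. Put
\[
 T=\sum_jv_jv_j^*\otimes T_j,\qquad S=\sum_j\|T_j\|_k\,v_jv_j^*.
\]
Then
\begin{equation}\label{eq:trace}
 \|T\|_k\le\|S\|_k,\qquad
 \|T\|_k^k\le(d_1d_2)^{1/k}\,\|T\|_\otimes\,\|S\|_k^{k-1}.
\end{equation}
The same holds for integrals of continuous families over a compact space.
\end{lemma}

\begin{proof}
Integrals are limits of finite sums, so we treat sums. After discarding zero
terms and rescaling the $v_j$, we may assume $\|T_j\|_k=1$. Let $V$ be the
matrix with columns $v_j$. Put $G=V^*V$ and $B=\bigoplus_jT_j$. Then
$S=VV^*$, and $T=(V\otimes1)B(V\otimes1)^*$ has the same nonzero eigenvalues
as $B^{1/2}(G\otimes1)B^{1/2}$. By \eqref{eq:ALT} with $t=k/2$ and
$\alpha=2$,
\begin{equation}\label{eq:kernel}
 \tr T^k\le\sum_{i,j}|(G^{k/2})_{ij}|^2\,\tr(T_i^{k/2}T_j^{k/2}).
\end{equation}
Each trace on the right is at most one by Cauchy--Schwarz. Hence
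$\tr T^k\le\tr G^k=\tr S^k$, which is the first bound.

Expand $T_i$ and $T_j$ in their eigenbases and use
$2x^{k/2}y^{k/2}\le xy^{k-1}+x^{k-1}y$. This gives
\[
 2\tr(T_i^{k/2}T_j^{k/2})\le\tr(T_iT_j^{k-1})+\tr(T_jT_i^{k-1}).
\]
The coefficients in \eqref{eq:kernel} are symmetric in $i,j$. They equal
$|\langle u_j,v_i\rangle|^2$, where $u_j=S^{k/2-1}v_j$. Therefore
\begin{align*}
 \tr T^k&\le\sum_{i,j}|\langle u_j,v_i\rangle|^2\tr(T_iT_j^{k-1})
 =\sum_j\tr\bigl(T\,(u_ju_j^*\otimes T_j^{k-1})\bigr)\\
 &\le\|T\|_\otimes\sum_j\|u_j\|^2\tr T_j^{k-1},
\end{align*}
where the last step follows by diagonalizing $T_j$. H\"older's inequality
gives $\tr T_j^{k-1}\le d_2^{1/k}$ and
$\sum_j\|u_j\|^2=\tr S^{k-1}\le d_1^{1/k}\|S\|_k^{k-1}$.
\end{proof}

\section{A perturbed extension problem}\label{sec:perturbed}

We perturb the extremal problem in two ways. Vectors are replaced by
positive operators, so that Lemma~\ref{lem:trace} applies. We also insert
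random phases and take an $L^q$ average over them, so that the inverse
theorem applies.

\subsection{Random phases and smoothing}

Let $Y=\T^{\cR\times I}$ carry its Haar probability measure, where
$\T=\R/\Z$. For $y\in Y$ and $\xi\in\R$, let $y+\xi\in Y$ have coordinates
$y(\rho,i)+\xi\rho t_i$. For $w=i_1\cdots i_n$ put
\[
 \theta_w(y)=\sum_{j=1}^ny(r_{w|(j-1)},i_j),
 \qquad\text{so that}\qquad\theta_w(y+\xi)=\theta_w(y)+\xi t_w.
\]
The $n$ coordinates in this sum are distinct, since $|r_{w|j}|$ strictly
decreases with $j$. For $h\in\cH_r$ define
\[
 v_r(y)=\bigl(\sqrt{p_w}\,e(-\theta_w(y))\bigr)_{w\in W_r},\qquad
 F_h(y)=\langle h,v_r(y)\rangle,
\]
and
\[
 Z_h(y)=\int_0^{1/|r|}|F_h(y+\xi)|^s\dd\xi.
\]
Then $\|v_r(y)\|\le1$, and $F_h(0+\xi)$ is the earlier function $F_h(\xi)$.
For any fixed $y$, the function $\xi\mapsto F_h(y+\xi)$ equals $F_{h'}(\xi)$
for some $h'$ with $|h'_w|=|h_w|$.

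\begin{lemma}\label{lem:smoothing}
For every $\eps>0$ there are $A_1>0$ and a finite set $D\subset\Gamma$ with
the following property. Let $R\ge2$ and
$n=\lfloor\log R/\log(1/r_+)\rfloor$. Let $|r|\ge1/R$, and let $h\in\cH_r$
be a unit vector. There are unit vectors $h_1,\dots,h_m\in\cH_r$ and
trigonometric polynomials $\Phi_1,\dots,\Phi_m$ on $Y$ such that
\begin{equation}\label{eq:smoothing}
 |F_h|^s\lesssim_\eps\frac{R^\eps}m\sum_{j=1}^m|F_{h_j}|^s*\Phi_j,
 \qquad0\le\Phi_j\le R^{A_1},\qquad\int_Y\Phi_j=1,
\end{equation}
and all frequencies of the functions $\xi\mapsto\Phi_j(y+\xi)$ lie in
$\Delta_n(D)$.
\end{lemma}

\begin{proof}
Let $b$ and $H$ be large integers. We group words by the ratios of their
blocks, as in \cite{SSS}. Two words of $W_r$ are in the same class if they
have the same length $n'\le n$ and the same ratio $r_{w|jb}$ for every
$jb\le n'$. The number of classes is
\[
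 m\le(n+1)(b+1)^{\#I\cdot n/b}.
\]
Fix a class $V$ and a word $w_0\in V$. Every coordinate occurring in some
$\theta_w$, $w\in V$, has the form $(r_{w_0|jb}\,r_u,i)$, where $jb<n'$ and
the word $u$ has length $|u|<b$. The set $\Omega$ of these coordinates has
at most $C_bn$ elements. Define the product of Fej\'er kernels
\[
 \Phi_V(y)=\prod_{\alpha\in\Omega}\ \sum_{|l|<H}
 \Bigl(1-\frac{|l|}H\Bigr)e(l\,y(\alpha)).
\]
It is nonnegative, has integral one, and is at most $H^{C_bn}\le R^{A_1}$
for a suitable $A_1$. The frequencies of $\xi\mapsto\Phi_V(y+\xi)$ lie in
$\Delta_n(D)$, where
\[
 D=\Bigl\{\sum_{|u|<b}\sum_{i\in I}l_{u,i}\,r_ut_i:\
 l_{u,i}\in\Z,\ |l_{u,i}|<H\Bigr\}.
\]
Each $\theta_w$, $w\in V$, is a sum of $n'$ distinct coordinates from
$\Omega$. Hence $F_{h\one_V}*\Phi_V=(1-1/H)^{n'}F_{h\one_V}$. By Jensen's
inequality,
\[
 |F_h|^s\le m^{s-1}\sum_V|F_{h\one_V}|^s
 \le m^{s-1}(1-1/H)^{-sn}\sum_V|F_{h\one_V}|^s*\Phi_V.
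\]
Each $h\one_V$ is a unit vector times a scalar in $[0,1]$. Choose $b$ and
$H$, depending on $\eps$, so that $m^s(1-1/H)^{-sn}\lesssim_\eps R^\eps$.
\end{proof}

The following consequence is the only use of (S).

\begin{corollary}\label{cor:long}
Assume \textup{(S)} and let $\eps>0$. There are $A\ge1$ and a sequence of
values $R\to\infty$ such that
\[
 \frac1{|J|}\int_J|F_h(y+\xi)|^s\dd\xi\lesssim_\eps R^\eps\Lambda_s(r)
\]
whenever $|r|\ge1/R$, $h\in\cH_r$ is a unit vector, $y\in Y$, and $J$ is an
interval with $|J|\ge R^A$.
\end{corollary}

\begin{proof}
Take $D$ from Lemma~\ref{lem:smoothing}, and then $c$ and $n$ from (S). Put
$R=r_+^{-n}$, and choose $A\ge1$ with $r_+^A\le c$. After changing $y$, we
may assume that $J$ starts at $0$. By \eqref{eq:smoothing}, it suffices to
bound the average over $J$ of
\[
 G(\xi)=\int_Y|F_{h_j}(x)|^s\,\Phi_j(y-x+\xi)\dd x
 =\int_Y|F_{h_j}(y-x+\xi)|^s\,\Phi_j(x)\dd x.
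\]
The first expression shows that $G$ is a nonnegative trigonometric
polynomial whose nonzero frequencies have modulus at least
$c^n\ge1/|J|$. The second shows that $\Mean G\le\Lambda_s(r)$. Fix a
Schwartz function $\psi\ge\one_{[0,1]}$ with
$\supp\widehat\psi\subset(-1,1)$. Then
\[
 \int_JG\le\int_\R G(\xi)\psi(\xi/|J|)\dd\xi
 =|J|\,\widehat\psi(0)\Mean G.\qedhere
\]
\end{proof}

\subsection{Reduction to product vectors}

Put $a=s/2\ge1$. Fix $1<q<\infty$ and an even integer $k\ge2$. For a
positive operator $\sigma$ on $\cH_r$, define
\[
 Z_\sigma(y)=\int_0^{1/|r|}\langle\sigma v_r(y+\xi),v_r(y+\xi)\rangle^a\dd\xi.
\]
For $\sigma=hh^*$ this is $Z_h$. The perturbed constants are
\[
 K(r)=\max_{\sigma\ge0,\ \|\sigma\|_{k'}\le1}\|Z_\sigma\|_{L^q(Y)},
 \qquad\bK(R)=\max_{r\in\cR,\ |r|\ge1/R}K(r).
\]
They satisfy $1\le\bK(R)\le R$ for $R\ge1$.

We also need a version with two blocks of digits. For $\rho,\rho'\in\cR$ and
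a positive operator $\sigma$ on $\cH_{\rho'}\otimes\cH_\rho$, put
\begin{align*}
 \Psi_\sigma(x,y)&=\bigl\langle\sigma(v_{\rho'}(x)\otimes v_\rho(y)),
 v_{\rho'}(x)\otimes v_\rho(y)\bigr\rangle,\\
 \widetilde Z_\sigma(x,y)&=\int_0^{1/|\rho'|}\!\!\int_0^{1/|\rho|}
 \Psi_\sigma(x+\tau,\,y+\tau/\rho+u)^a\dd u\dd\tau.
\end{align*}
Let $K(\rho',\rho)$ be the maximum of $\|\widetilde Z_\sigma\|_{L^q(Y^2)}$
over $\|\sigma\|_{k'}\le1$. Let $K^\otimes(\rho',\rho)$ be the maximum over
the projections $\sigma=(f\otimes g)(f\otimes g)^*$, where $f$ and $g$ are
unit vectors.

\begin{lemma}\label{lem:split}
Let $M\ge1$ and $R>1/r_-$. Either $\bK(r_-MR)\le\bK(R)$, or there are
$\rho,\rho'\in\cR$ such that
\[
 \frac1R\le|\rho|\le\frac1{r_-R},\qquad|\rho'|\ge\frac1M,\qquad
 \bK(r_-MR)\lesssim(\log2R)^CK(\rho',\rho).
\]
\end{lemma}

\begin{proof}
Let $r$ and $\sigma$ attain $\bK(r_-MR)$. We may assume $|r|<1/R$. Each word
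of $W_r$ then factors uniquely as $wu$ with $w\in\cC(r_-R)$. Partition $W_r$
according to $\rho=r_w$, and let $\Pi_\rho$ be the corresponding coordinate
projections. The numbers $\rho$ and $\rho'=r/\rho$ obey the stated bounds,
and \eqref{eq:count} bounds the number of parts. The part belonging to
$\rho$ is identified with a subset of $W_{\rho'}\times W_\rho$. Thus
$\sigma_\rho=\Pi_\rho\sigma\Pi_\rho$ is a positive operator on
$\cH_{\rho'}\otimes\cH_\rho$, and $\|\sigma_\rho\|_{k'}\le1$.

Define $y^\rho\in Y$ by $y^\rho(r',i)=y(\rho r',i)$. Then
\[
 \theta_{wu}(y)=\theta_w(y)+\theta_u(y^\rho),\qquad
 (y+\xi)^\rho=y^\rho+\rho\xi.
\]
The phases $\theta_w(y)$, $w\in W_\rho$, involve only coordinates $(r',i)$
with $|r'|>|\rho|$. The point $y^\rho$ is Haar distributed and independent
of these coordinates. By the triangle inequality for the seminorm
$\langle\sigma\,\cdot,\cdot\rangle^{1/2}$, there is therefore a $\rho$ with
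\[
 \|Z_\sigma\|_q\lesssim(\log2R)^C
 \Bigl\|\int_0^{1/|r|}\Psi_{\sigma_\rho}(x+\rho\xi,y+\xi)^a\dd\xi
 \Bigr\|_{L^q(Y^2)}.
\]
For fixed $x$, $y$ and $\xi$, apply \eqref{eq:reproduce} to
$\tau\mapsto v_{\rho'}(x+\tau)$. This gives
\[
 \Psi_{\sigma_\rho}(x+\rho\xi,y+\xi)^a\lesssim
 \int_\R\Psi_{\sigma_\rho}(x+\tau,y+\xi)^a\,\omega(\rho\xi-\tau)\dd\tau.
\]
Integrate over $0\le\xi\le1/|r|$ and substitute $\xi=\tau/\rho+u$, so that
the weight becomes $\omega(\rho u)$. If $|\rho|u\in[j,j+1]$ with $j\in\Z$,
then $\tau=\rho\xi-\rho u$ lies in an interval of length
$1/|\rho'|+1\le2/|\rho'|$ that does not depend on $(x,y)$. This range of $u$
contributes at most $C\omega(j)$ times a sum of two translates of
$\widetilde Z_{\sigma_\rho}$. Translation preserves the $L^q(Y^2)$ norm, and
$\sum_j\omega(j)<\infty$.
\end{proof}

\begin{proposition}\label{prop:product}
For $\rho,\rho'\in\cR$ we have $K(\rho',\rho)\le K(\rho')K(\rho)$ and
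\begin{equation}\label{eq:product}
 K(\rho',\rho)^k\le|\rho\rho'|^{-C_0a/k}\,K^\otimes(\rho',\rho)\,
 \bigl(K(\rho')K(\rho)\bigr)^{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Put $b=aq>a$. In mixed norms the leftmost variable is integrated last. By
duality of Schatten norms and H\"older's inequality, the definition of
$K(r)$ gives
\begin{equation}\label{eq:dual}
 \Bigl\|\int_Y\int_0^{1/|r|}U(y,\xi)\,(v_rv_r^*)(y+\xi)\dd\xi\dd y\Bigr\|_k
 \le K(r)^{1/a}\|U\|_{L^{b'}_yL^{a'}_\xi}
 \qquad(U\ge0).
\end{equation}
Let $\sigma$ attain $K(\rho',\rho)$. The function
$\Psi_\sigma(x+\tau,y+\tau/\rho+u)$ has norm $K(\rho',\rho)^{1/a}$ in
$L^b_{x,y}L^a_{\tau,u}$. Its norming function $U(x,\tau,y,u)$, of norm one
in $L^{b'}_{x,y}L^{a'}_{\tau,u}$, is a constant multiple of
$\Psi_\sigma(x+\tau,y+\tau/\rho+u)^{a-1}\widetilde Z_\sigma(x,y)^{q-1}$. In
particular, $U$ is continuous and nonnegative. Define
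\begin{align*}
 T_{x,\tau}&=\iint U(x,\tau,y,u)\,(v_\rho v_\rho^*)(y+\tau/\rho+u)\dd u\dd y,\\
 T&=\iint(v_{\rho'}v_{\rho'}^*)(x+\tau)\otimes T_{x,\tau}\dd\tau\dd x,\\
 S&=\iint\|T_{x,\tau}\|_k\,(v_{\rho'}v_{\rho'}^*)(x+\tau)\dd\tau\dd x.
\end{align*}
By the choice of $U$ and by H\"older's inequality,
\[
 K(\rho',\rho)^{1/a}=\tr(\sigma T)\le\|T\|_k,\qquad
 \|T\|_\otimes\le K^\otimes(\rho',\rho)^{1/a}.
\]
Apply \eqref{eq:dual} to $S$, and then to each $T_{x,\tau}$ after
translating $y$. We obtain
\[
 \|S\|_k\le\bigl(K(\rho')K(\rho)\bigr)^{1/a}
 \|U\|_{L^{b'}_xL^{a'}_\tau L^{b'}_yL^{a'}_u}
 \le\bigl(K(\rho')K(\rho)\bigr)^{1/a}.
\]
The last step interchanges $\tau$ and $y$ by Minkowski's inequality, using
$b'\le a'$. Both assertions now follow from Lemma~\ref{lem:trace} and
\eqref{eq:count}.
\end{proof}

\begin{corollary}\label{cor:gamma}
The limit $\gamma(q,k)=\lim_{R\to\infty}\log\bK(R)/\log R$ exists. For every
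$\delta>0$ there is $q>1$ such that $\gamma(q,k)\ge\kappa-\delta$ for all
even $k\ge2$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:split} and Proposition~\ref{prop:product} give
$\bK(r_-MR)\le C(\log2R)^C\bK(M)\bK(R)$. By iteration, the upper limit is at
most $\log(C(\log2R)^C\bK(R))/\log(r_-R)$ for every $R>1/r_-$. Hence the
limit exists.

Let $|r|\ge1/R$, and integrate \eqref{eq:smoothing} over the points $0+\xi$
with $0\le\xi\le1/|r|$. Since $\|\Phi_j\|_{q'}\le R^{A_1/q}$, we get
\[
 \int_0^{1/|r|}|F_h(\xi)|^s\dd\xi
 \lesssim_\eps R^\eps\max_j\,(Z_{h_j}*\Phi_j)(0)
 \le R^{\eps+A_1/q}\bK(R).
\]
Lemma~\ref{lem:discrete}(ii) now gives
$\kappa\le\gamma(q,k)+\eps+A_1/q$. Take $\eps=\delta/2$ and then $q$ large.
The constant $A_1$ depends on neither $q$ nor $k$.
\end{proof}

\section{The exact exponent}\label{sec:main}

\subsection{The inverse theorem}

We use the following part of Shmerkin's theorem \cite[Theorem~2.1]{Sh},
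rescaled to the integers.

\begin{theorem}[Shmerkin]\label{thm:inverse}
Let $1<q<\infty$, $0<\delta<1$ and $L_0\ge2$. There are a power of two
$L\ge L_0$ and $\eps_1>0$ such that the following holds for all large
$\ell$. Put $M=L^\ell$, and let $z,\eta$ be nonzero nonnegative functions
supported on $\{0,\dots,M-1\}$ with
\[
 \|\eta*z\|_q\ge M^{-\eps_1}\|\eta\|_1\|z\|_q.
\]
Then there are $X,B\subset\{0,\dots,M-1\}$ and $\beta\in[0,1]$ such that:
\begin{enumerate}
\item[\textup{(i)}] $\|z\one_X\|_q\ge M^{-\delta}\|z\|_q$ and
$\max_Xz\le2\min_Xz$;
\item[\textup{(ii)}] $\sum_{j\in B}\eta(j)\ge M^{-\delta}\|\eta\|_1$, and
some translate of $B$ modulo $M$ does not branch at $\beta\ell$ of the
levels;
\item[\textup{(iii)}] $\#X\ge M^{(1-\delta)(1-\beta)}$.
\end{enumerate}
\end{theorem}

In \cite{Sh}, translates of $X$ and $B$ are trees with constant branching
numbers on each level. On each level, either $B$ has branching number one or
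$X$ has branching number at least $L^{1-\delta}$. Multiplying over the
levels gives (iii). We convolve on $\Z$; reduction modulo $M$ can only
increase $\|\eta*z\|_q$.

\subsection{The upper bound}

\begin{theorem}\label{thm:main}
If \textup{(S)} holds, then $\kappa=\max\{0,P\}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:kappa}, we may assume $\kappa>0$ and must prove
$\kappa\le P$.

\smallskip
\noindent\emph{Step 1: Choice of parameters.}
Fix $\eps>0$, and take $A$ and the sequence of values $R$ from
Corollary~\ref{cor:long}. Next fix $0<\delta<\kappa/10$, and take $q$ from
Corollary~\ref{cor:gamma}. Apply Theorem~\ref{thm:inverse} with $q$,
$\delta$ and the number $L_0(\delta)$ of Proposition~\ref{prop:kappa}. This
gives $L$ and $\eps_1$, and we may assume $\eps_1\le\delta$. Finally choose
an even $k$ with $2C_0a/k\le\eps_1/4$, and put
\[
 \gamma=\gamma(q,k)\ge\kappa-\delta>0.
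\]
Let $R$ tend to infinity along the sequence, and let $M=L^\ell$ be the least
power of $L$ with $M\ge R^A$. Thus $R\le M\le LR^A$. All terms $o(1)$ refer
to this limit, with the other parameters fixed.

\smallskip
\noindent\emph{Step 2: A near-extremal product vector.}
Since $\gamma>0$, the quantity $\bK(r_-MR)=(MR)^\gamma M^{o(1)}$ exceeds
$\bK(R)$ for large $R$. Lemma~\ref{lem:split} gives $\rho,\rho'$ with
$1/R\le|\rho|\le1/(r_-R)$, $|\rho'|\ge1/M$, and
\[
 K(\rho',\rho)\ge(MR)^\gamma M^{-o(1)},\qquad
 K(\rho')\le M^{\gamma+o(1)},\qquad K(\rho)\le R^\gamma M^{o(1)}.
\]
Also $|\rho\rho'|^{-C_0a/k}\le M^{\eps_1/4}$. By \eqref{eq:product}, there
are unit vectors $f\in\cH_{\rho'}$ and $g\in\cH_\rho$ such that
\[
 \widetilde Z(x,y)=\int_0^{1/|\rho'|}|F_f(x+\tau)|^s\,Z_g(y+\tau/\rho)\dd\tau
\]
satisfies
\begin{equation}\label{eq:near}
 \|\widetilde Z\|_{L^q(Y^2)}\ge(MR)^\gamma M^{-\eps_1/2}.
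\end{equation}

\smallskip
\noindent\emph{Step 3: Near-equality in Young's inequality.}
Put $Z(y)=\int_{-1/|\rho|}^{2/|\rho|}|F_g(y+u)|^s\dd u$, a sum of three
translates of $Z_g$. For integers $0\le j<M$ define
\[
 \eta_x(j)=\int_{[j,j+1]\cap[0,1/|\rho'|]}|F_f(x+\tau)|^s\dd\tau,
 \qquad z_y(j)=Z(y-j/\rho),
\]
and extend both functions by zero. If $j\le\tau\le j+1$, then
$Z_g(y+\tau/\rho)\le Z(y+j/\rho)$. Hence, for $0\le n<M$,
\[
 \widetilde Z(x,y-n/\rho)\le\sum_j\eta_x(j)\,Z\bigl(y-(n-j)/\rho\bigr)
 =(\eta_x*z_y)(n)+(\eta_x*z_{y+M/\rho})(n+M).
\]
The two terms correspond to $j\le n$ and $j>n$. Take the $L^q$ norm in
$(x,y,n)$ and use translation invariance of Haar measure. This gives
\begin{equation}\label{eq:transfer}
 M^{1/q}\|\widetilde Z\|_{L^q(Y^2)}
 \le2\Bigl(\iint\|\eta_x*z_y\|_q^q\dd x\dd y\Bigr)^{1/q}.
\end{equation}
With the convention $0/0=0$, put
\[
 \alpha_1(x)=\frac{\|\eta_x\|_1}{M^\gamma},\qquad
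 \alpha_2(y)=\frac{\|z_y\|_q}{M^{1/q}R^\gamma},\qquad
 \alpha_3(x,y)=\frac{\|\eta_x*z_y\|_q}{\|\eta_x\|_1\|z_y\|_q}\le1.
\]
We have $\|\eta_x\|_1=Z_f(x)$ and $\|Z\|_q\le3K(\rho)$. So $\alpha_1$ and
$\alpha_2$ have $L^q(Y)$ norms at most $M^{o(1)}$. By \eqref{eq:near} and
\eqref{eq:transfer},
\[
 \|\alpha_1\alpha_2\alpha_3\|_{L^q(Y^2)}\ge\tfrac12M^{-\eps_1/2}.
\]
The set on which some $\alpha_i$ is less than $M^{-\eps_1}$ contributes at
most $M^{-\eps_1+o(1)}$ to this norm. For large $R$ we can therefore fix
$(x,y)$ such that $\eta=\eta_x$ and $z=z_y$ satisfy
\begin{equation}\label{eq:pair}
 \begin{gathered}
 \|\eta\|_1\ge M^{\gamma-\eps_1},\qquad
 \|z\|_q\ge M^{1/q-\eps_1}R^\gamma,\\
 \|\eta*z\|_q\ge M^{-\eps_1}\|\eta\|_1\|z\|_q.
 \end{gathered}
\end{equation}
Let $X$, $B$ and $\beta$ be given by Theorem~\ref{thm:inverse}.

\smallskip
\noindent\emph{Step 4: Branching on almost all levels.}
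By Lemma~\ref{lem:discrete}(i),
\[
 \sum_{j\in B}\eta(j)=\int_0^1
 \sum_{\substack{j\in B\\ j+\tau\le1/|\rho'|}}|F_f(x+\tau+j)|^s\dd\tau
 \lesssim N(B).
\]
If $\widetilde B$ is a translate of $B$ modulo $M$, then two ordinary
translates of $\widetilde B$ cover $B$. Hence $N(B)\le2N(\widetilde B)$.
Combining Theorem~\ref{thm:inverse}(ii), \eqref{eq:pair} and
\eqref{eq:branching}, we get
\[
 M^{\kappa-3\delta}\le\sum_{j\in B}\eta(j)
 \lesssim M^{\kappa(1-\beta)+\delta}.
\]
Thus $\beta\le5\delta/\kappa$ for large $R$. Since $\kappa\le1$,
Theorem~\ref{thm:inverse}(iii) gives $\#X\ge M^{1-6\delta/\kappa}$.

\smallskip
\noindent\emph{Step 5: Comparison with the mean.}
By Theorem~\ref{thm:inverse}(i) and \eqref{eq:pair},
\begin{equation}\label{eq:lower}
 \|z\|_1\ge\tfrac12(\#X)^{1-1/q}\|z\one_X\|_q
 \ge\tfrac12M^{1-8\delta/\kappa}R^{\kappa-\delta}.
\end{equation}
On the other hand, $\|z\|_1\le3\int_J|F_g(y+u)|^s\dd u$ for an interval $J$
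of length $(M+2)/|\rho|\ge R^A$. Corollary~\ref{cor:long} and
\eqref{eq:moments} give
\begin{equation}\label{eq:upper}
 \|z\|_1\lesssim_\eps MR^\eps\,\frac{\Lambda_s(\rho)}{|\rho|}
 \le MR^\eps|\rho|^{-P}\lesssim MR^{P+\eps}.
\end{equation}
Compare \eqref{eq:lower} with \eqref{eq:upper}, use $M\le LR^A$, and let
$R\to\infty$. We obtain
\[
 \kappa\le P+\eps+\delta+8A\delta/\kappa.
\]
The constant $A$ was chosen before $\delta$. Letting $\delta\to0$ and then
$\eps\to0$ completes the proof.
\end{proof}

\section{Global estimates and explicit thresholds}\label{sec:applications}

\subsection{The separation condition}

The following verification uses standard arguments; compare \cite{Ho}.

\begin{proposition}\label{prop:S}
\begin{enumerate}
\item[\textup{(i)}] If all $r_i$ and $t_i$ are algebraic, then \textup{(S)}
holds.
\item[\textup{(ii)}] Fix real numbers $t_i$ and $c_i$ with $0<|c_i|\le1$,
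and put $r_i=\lambda c_i$. Then \textup{(S)} holds for all $\lambda\in(0,1)$
outside a set of Hausdorff dimension zero.
\end{enumerate}
In particular, for fixed $(t_i)$, condition \textup{(S)} holds for almost
every $(r_i)$.
\end{proposition}

\begin{proof}
In case (i), the set $\Delta_n(D)$ lies in a fixed number field. Its
elements have a common denominator at most $C^n$, and their conjugates have
modulus at most $C^n$, where $C$ depends on $D$. A nonzero algebraic integer
has norm of modulus at least one, and (S) follows.

For (ii), write the elements of $D$ as integer combinations of the products
$r_wt_i$. There are countably many finite sets of such expressions. We may
therefore fix one of them, and also a compact interval $J\subset(0,1)$ for
$\lambda$. The expressions are polynomials in $\lambda$, of degree at most
$b$, say. The elements of $\Delta_n(D)$ are the values of at most $C^n$
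polynomials
\[
 Q(\lambda)=\sum_{j=0}^n\lambda^jc_{w|j}\,d_j(\lambda),
\]
where $c_w$ is the product of the $c_i$ along $w$. The coefficient of
$\lambda^j$ in $Q$ is $c_{w|\max\{j-b,0\}}$ times an element of a finite set
that does not depend on $n$. If $Q\not\equiv0$, divide it by its lowest
nonzero term, whose modulus on $J$ is at least $C^{-n}$. Since $|c_i|\le1$,
the quotient $Q_1$ has uniformly bounded coefficients, and $Q_1(0)=1$.

Fix a disc centered at $0$, of radius less than one, whose interior contains
$J$. By Jensen's formula, $Q_1$ has at most $m$ zeros $z_l$ in this disc,
where $m\ge1$ is independent of $n$. Dividing by the Blaschke product and
applying Harnack's inequality gives
$|Q_1(\lambda)|\ge C^{-1}\prod_l|\lambda-z_l|$ on $J$. Hence, for small
$c>0$, the set $\{\lambda\in J:0<|Q(\lambda)|<c^n\}$ is covered by $m$
intervals of length $2(Cc)^{n/m}$.

If (S) fails at $\lambda$ for this $D$, then for every $c$ and all large
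$n$, the point $\lambda$ lies in one of these $mC^n$ intervals. Such points
form a set of dimension at most $m\log C/\log(1/(Cc))$, which tends to zero
with $c$. The last assertion follows by integrating over rays, since (S) is
a Borel condition.
\end{proof}

\subsection{From local to global estimates}

The next lemma is an elementary $L^2$ form of the $\eps$-removal principle;
see \cite{Ta,LW}.

\begin{lemma}\label{lem:removal}
Suppose $|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta}$ for some $\beta>0$, and
$E_s(R)=R^{o(1)}$. Then \eqref{eq:ext} holds for every exponent greater than
$s$.
\end{lemma}

\begin{proof}
Let $\|g\|_{L^2(\mu)}=1$ and $0<t<1$, and let $B$ be a compact subset of
$\{|\widehat{g\mu}|>t\}$. Choose $R=Ct^{-2/\beta}\ge1$ so that
$|\widehat\mu(\xi)|\le t^2/2$ for $|\xi|\ge R$. On $B$, let $c(\xi)$ be the
unimodular function with $c\,\widehat{g\mu}=|\widehat{g\mu}|$. If
$\xi_1,\dots,\xi_m\in B$ are $R$-separated, then
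\[
 m^2t^2\le\Bigl\|\sum_jc(\xi_j)e(\xi_j\,\cdot)\Bigr\|_{L^2(\mu)}^2
 \le m+\tfrac12m^2t^2,
\]
so $m\le2t^{-2}$. The open $R$-neighborhood of $B$ therefore has measure at
most $R_1=8Rt^{-2}$. Its components split $B$ into sets $B_j$ of diameter at
most $R_1$ and mutual distance at least $R$.

Put $u_j(x)=\int_{B_j}c(\xi)e(\xi x)\dd\xi$. By duality,
$\|u_j\|_{L^2(\mu)}\le E_s(R_1)^{1/s}|B_j|^{1/s'}$. Since $2/s'\ge1$,
\[
 t^2|B|^2\le\Bigl\|\sum_ju_j\Bigr\|_{L^2(\mu)}^2
 \le E_s(R_1)^{2/s}|B|^{2/s'}+\tfrac12t^2|B|^2.
\]
It follows that $|B|\le2^{s/2}t^{-s}E_s(R_1)\lesssim_\eps t^{-s-\eps}$ for
every $\eps>0$. As $|\widehat{g\mu}|\le1$, integration in $t$ proves the
lemma.
\end{proof}

We also use Solomyak's theorem \cite[Theorem~1.3]{So}: there is a set of
Hausdorff dimension zero in $(0,1)^I$ such that, if $(r_i)\in(0,1)^I$ is not
in this set and the $\varphi_i$ have no common fixed point, then
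$\widehat\mu$ has power decay for all positive weights.

\begin{corollary}\label{cor:global}
If \textup{(S)} holds and $\widehat\mu$ has power decay, then \eqref{eq:ext}
holds for $s>s_c(\mu)$ and fails for $2\le s<s_c(\mu)$. For fixed distinct
$t_i$, this applies to almost every $(r_i)\in(0,1)^I$ and all weights.
\end{corollary}

\begin{proof}
If $s>s_c(\mu)$, choose $s_0\in(s_c(\mu),s)$. Then $P(s_0)\le0$, and we
apply Theorem~\ref{thm:main} and Lemma~\ref{lem:removal} at $s_0$. If
$2\le s<s_c(\mu)$, then $P(s)>0$, so $E_s$ is unbounded. The last assertion
follows from Proposition~\ref{prop:S} and Solomyak's theorem, since a common
fixed point occurs only for a null set of ratios.
\end{proof}

This completes the proof of Main Theorem A.

\subsection{Equal ratios and Bernoulli convolutions}

\begin{theorem}\label{thm:homogeneous}
Let $\nu$ and $\mu_\lambda$ be as in Main Theorem B. If $\lambda$ is
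transcendental over the field $\mathbb Q(t_i:i\in I)$, then
\begin{equation}\label{eq:one-level}
 P(s)=\frac{\log(\Lambda_s(\nu)/\lambda)}{\log(1/\lambda)}\qquad(s\ge2).
\end{equation}
For $\lambda$ outside a set of Hausdorff dimension zero and $s>2$, the
estimate \eqref{eq:ext} holds if $\Lambda_s(\nu)<\lambda$ and fails if
$\Lambda_s(\nu)>\lambda$.
\end{theorem}

\begin{proof}
Let $G$ be the closure of $\{(\xi t_i)_{i\in I}:\xi\in\R\}$ in $\T^I$. By
the Kronecker--Weyl theorem, $\Lambda_s(\nu)^{1/s}$ is the norm of the
operator
\[
 \ell^2(I)\to L^s(G),\qquad h\mapsto\sum_i\sqrt{p_i}\,h_i\,e(x_i).
\]
By transcendence, an integer relation $\sum_{j,i}l_{j,i}\lambda^jt_i=0$
forces $\sum_il_{j,i}t_i=0$ for every $j$. Hence the flow
$(\xi\lambda^jt_i)_{0\le j<n,\,i\in I}$ equidistributes in $G^n$. It follows
that $\Lambda_s(\lambda^n)^{1/s}$ is the norm of the $n$th tensor power of
the operator. Since $s\ge2$, Minkowski's inequality and testing on product
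vectors give $\Lambda_s(\lambda^n)=\Lambda_s(\nu)^n$. This proves
\eqref{eq:one-level}.

Transcendence fails for only countably many $\lambda$. Condition (S) and
power decay hold outside sets of dimension zero, by
Proposition~\ref{prop:S}(ii) and by Solomyak's theorem on the diagonal. The
function $s\mapsto\Lambda_s(\nu)$ is continuous. Hence $s>2$ and
$\Lambda_s(\nu)<\lambda$ imply $s>s_c(\mu_\lambda)$, and
Corollary~\ref{cor:global} applies. If $\Lambda_s(\nu)>\lambda$, then
$P(s)>0$, so $E_s$ is unbounded.
\end{proof}

\begin{corollary}\label{cor:bernoulli}
For $\nu=(\delta_0+\delta_1)/2$ we have
$\Lambda_s(\nu)=\int_0^1|\cos\pi x|^s\dd x$, and Main Theorem C holds.
\end{corollary}

\begin{proof}
If $|h_0|^2+|h_1|^2=1$ and $u=2|h_0h_1|\in[0,1]$, then
\[
 \int_0^1\Bigl|\frac{h_0+h_1e(x)}{\sqrt2}\Bigr|^s\dd x
 =\int_0^1\Bigl(\frac{1+u\cos2\pi x}2\Bigr)^{s/2}\dd x.
\]
The right side is even and convex in $u\in[-1,1]$, so it is largest at
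$u=1$. This gives the formula. The resulting function of $s\ge2$ decreases
strictly from $1/2$ to $0$. Thus $s(\lambda)$ is well defined, and
Theorem~\ref{thm:homogeneous} gives the estimate for $s>s(\lambda)$.

Now let $\lambda$ be transcendental and $2\le s<s(\lambda)$. The vector
$h=(2^{-n/2})_{w\in I^n}$ satisfies $\Mean|F_h|^s=\Lambda_s(\nu)^n$. With
$c_0$ as in Lemma~\ref{lem:discrete}, choose $\xi_0$ so that the average of
$|F_h|^s$ over $\xi_0+[0,c_0\lambda^{-n}]$ is at least half this mean.
Define $g$ by
\[
 g\nu_\lambda=2^{-n}\sum_{w\in I^n}e(\xi_0t_w)\,\varphi_w\nu_\lambda.
\]
Then $|g|\le1$ and
$\widehat{g\nu_\lambda}(\xi)=F_h(\xi_0+\xi)\widehat{\nu_\lambda}(\lambda^n\xi)$.
Hence
$\|\widehat{g\nu_\lambda}\|_s^s\gtrsim(\Lambda_s(\nu)/\lambda)^n\to\infty$.
\end{proof}

\subsection{Two examples}

The first example is an explicit Cantor measure whose local threshold lies
strictly between the even integers $2$ and $4$.

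\begin{example}\label{ex:rational}
For $\nu_{2/5}$, the constant $E_s(R)$ is $R^{o(1)}$ when $s\ge3.56$, and it
grows like a positive power of $R$ when $2\le s\le3.29$.
\end{example}

\begin{proof}
Condition (S) holds by Proposition~\ref{prop:S}(i). The leading coefficient
of an integer polynomial vanishing at $2/5$ is divisible by $5$. So no
nontrivial relation occurs when $\Mean|F_h|^s$ is expanded for $s=2,4,6$,
and \eqref{eq:one-level} remains valid at these three exponents. The values
of $\Lambda_s(\nu)$ are $1/2$, $3/8$ and $5/16$. The corresponding values of
$P(s)\log(5/2)$ are
\[
 \log\tfrac54,\qquad\log\tfrac{15}{16},\qquad\log\tfrac{25}{32}.
\]
By H\"older's inequality, $P$ is a supremum of convex functions. On $[2,4]$
it therefore lies below its chord, and above the line through its values at
$4$ and $6$. This gives
\[
 3.29<4-\frac{2\log(16/15)}{\log(6/5)}\le s_c(\nu_{2/5})
 \le2+\frac{2\log(5/4)}{\log(4/3)}<3.56.
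\]
Now apply Theorem~\ref{thm:main}.
\end{proof}

The second example concerns the theme of \cite{Li}. For self-similar
measures of dimension less than one, the $L^q$-dimensions leave the critical
exponent almost unconstrained.

\begin{example}\label{ex:digits}
Fix $0<\alpha<1$. There are pairs of strongly separated self-similar
measures $\mu_m,\mu_m'$ with equal weights and the same ratios, whose common
dimension tends to $\alpha$, such that
\[
 p_{\rm res}(\mu_m)\to1,\qquad p_{\rm res}(\mu_m')\to\frac2{2-\alpha}.
\]
The second limit is the largest value that dimension $\alpha$ permits.
\end{example}

\begin{proof}
Let $\nu$ be uniform on $\{0,\dots,m-1\}$. Let $\nu'$ be uniform on
rationally independent digits $t_0,\dots,t_{m-1}$ with $|t_i-i|\le1/4$.
Choose $\lambda\in[m^{-1/\alpha}/2,m^{-1/\alpha}]$ outside the exceptional
sets of Theorem~\ref{thm:homogeneous} for both laws, and let $\mu_m,\mu_m'$
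be the resulting measures. Since $m\lambda\to0$, both are strongly separated
for large $m$. Both have dimension $\log m/\log(1/\lambda)$.

For $|x|\le1/(4m\sqrt s)$ we have
$|\widehat\nu(x)|\ge\cos(\pi mx)\ge1-5/(16s)$. Hence
$\Lambda_s(\nu)\ge1/(3m\sqrt s)$, and
$s_c(\mu_m)\ge(3m\lambda)^{-2}\to\infty$. For $\nu'$ the torus $G$ is
$\T^m$, and Khintchine's inequality gives
$m^{-s/2}\le\Lambda_s(\nu')\le(s/m)^{s/2}$. Hence $s_c(\mu_m')\to2/\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} H.~Araki, \emph{On an inequality of Lieb and Thirring},
Lett. Math. Phys. \textbf{19} (1990), 167--170.

\bibitem{BS} J.-G.~Bak and A.~Seeger, \emph{Extensions of the Stein--Tomas
theorem}, Math. Res. Lett. \textbf{18} (2011), 767--781.

\bibitem{BKTZ} S.~Baker, H.~Koivusalo, S.~Troscheit and X.~Zhang, \emph{On
the Fourier transform of random Bernoulli convolutions}, arXiv:2507.21605.

\bibitem{CFO1} M.~Carnovale, J.~M.~Fraser and A.~E.~de Orellana,
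\emph{$L^2$ restriction estimates from the Fourier spectrum},
arXiv:2412.14896.

\bibitem{CFO2} M.~Carnovale, J.~M.~Fraser and A.~E.~de Orellana,
\emph{Fourier restriction estimates based on $L^q$-dimensions: beyond
Stein--Tomas}, arXiv:2606.07143.

\bibitem{Ch} X.~Chen, \emph{A Fourier restriction theorem based on
convolution powers}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3897--3901.

\bibitem{CS} X.~Chen and A.~Seeger, \emph{Convolution powers of Salem
measures with applications}, Canad. J. Math. \textbf{69} (2017), 284--320.

\bibitem{Er} P.~Erd\H os, \emph{On the smoothness properties of a family of
Bernoulli convolutions}, Amer. J. Math. \textbf{62} (1940), 180--186.

\bibitem{HL} K.~Hambrook and I.~\L aba, \emph{On the sharpness of
Mockenhaupt's restriction theorem}, Geom. Funct. Anal. \textbf{23} (2013),
1262--1277.

\bibitem{Ho} M.~Hochman, \emph{On self-similar sets with overlaps and
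inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014),
773--822.

\bibitem{Ka} J.-P.~Kahane, \emph{Sur la distribution de certaines s\'eries
al\'eatoires}, Bull. Soc. Math. France, M\'em. \textbf{25} (1971), 119--122.

\bibitem{Ki} C.~King, \emph{Maximal $p$-norms of entanglement breaking
channels}, Quantum Inf. Comput. \textbf{3} (2003), 186--190.

\bibitem{LW} I.~\L aba and H.~Wang, \emph{Decoupling and near-optimal
restriction estimates for Cantor sets}, Int. Math. Res. Not. IMRN (2018),
2944--2966.

\bibitem{Li} J.~Li, \emph{Fourier restriction beyond dimension data: a
multiscale moment criterion}, arXiv:2610.11227.

\bibitem{Mi} T.~Mitsis, \emph{A Stein--Tomas restriction theorem for general
measures}, Publ. Math. Debrecen \textbf{60} (2002), 89--99.

\bibitem{Mo} G.~Mockenhaupt, \emph{Salem sets and restriction properties of
Fourier transforms}, Geom. Funct. Anal. \textbf{10} (2000), 1579--1587.

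\bibitem{PS} Y.~Peres and B.~Solomyak, \emph{Self-similar measures and
intersections of Cantor sets}, Trans. Amer. Math. Soc. \textbf{350} (1998),
4065--4087.

\bibitem{SSS} S.~Saglietti, P.~Shmerkin and B.~Solomyak, \emph{Absolute
continuity of non-homogeneous self-similar measures}, Adv. Math.
\textbf{335} (2018), 60--110.

\bibitem{Sh} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math.
(2) \textbf{189} (2019), 319--391.

\bibitem{SS} P.~Shmerkin and V.~Suomala, \emph{Spatially independent
martingales, intersections, and applications}, Mem. Amer. Math. Soc.
\textbf{251} (2018), no.~1195.

\bibitem{So} B.~Solomyak, \emph{Fourier decay for self-similar measures},
Proc. Amer. Math. Soc. \textbf{149} (2021), 3277--3291; arXiv:1906.12164.

\bibitem{Ta} T.~Tao, \emph{The Bochner--Riesz conjecture implies the
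restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\end{thebibliography}

\end{document}
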